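\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sC}{\mathscr{C}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title[Anosov perturbations in non-positive curvature]{Anosov perturbations of non-positively curved metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed real-analytic manifold of non-positive curvature, of any dimension, carries an Anosov metric if and only if its fundamental group contains no copy of $\Z^2$. The Anosov metric can be taken conformal and arbitrarily close to the given one. The same approximation holds for smooth metrics with no strip that is flat to infinite order. Finally, every smooth metric of non-positive curvature on a closed manifold with Gromov hyperbolic fundamental group is a limit of reversible Finsler metrics with Anosov geodesic flow. The proofs make the curvature negative in a suitable gauge, rather than pointwise.
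\end{abstract}

\maketitle

\section{Introduction}

Negative curvature makes a closed manifold hyperbolic in two ways: its geodesic flow is Anosov \cite{anosov67}, and its fundamental group is Gromov hyperbolic. In non-positive curvature, these properties come apart. A single parallel Jacobi field destroys the first, while it takes an entire Euclidean plane to destroy the second.

To be precise, let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$ and non-positive sectional curvature. A \emph{flat} is an isometrically embedded Euclidean plane in the universal cover $\widetilde M$. The group $\pi_1(M)$ is Gromov hyperbolic if and only if there are no flats \cite{eberlein72}, \cite[Theorem III.H.1.5]{bh99}. We call a metric \emph{Anosov} if its geodesic flow is. By \cite{eberlein73}, $g$ is Anosov if and only if no geodesic has a non-zero parallel Jacobi field orthogonal to it.

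An old question, which goes back to the study of visibility manifolds by Eberlein and O'Neill \cite{eo73}, asks whether the absence of flats forces $M$ to carry a metric of negative curvature. We study its dynamical form.

\medskip
\noindent\textit{Problem.} Suppose that $(M,g)$ has no flats. Does $M$ carry an Anosov metric? Is $g$ a limit of such metrics?
\medskip

To our knowledge, earlier results are limited to low dimensions.
\begin{itemize}
\item Surfaces. Both answers are positive, because the Ricci flow immediately makes the curvature negative. Jane and Ruggiero \cite{jr14} extended the approximation to certain surfaces without focal points. Guglielmo and Ruggiero \cite{gr26} recently built conformal paths of Anosov metrics on a related class of surfaces.
\item Dimension three. Geometrization gives a hyperbolic metric on $M$, but says nothing about metrics close to $g$.
\item Higher dimensions. The Ricci flow does not preserve non-positive curvature, and we know of no general result on either question.
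\end{itemize}

We answer both questions positively for real-analytic metrics in all dimensions. For smooth metrics, we do so under a finite-order condition, and with no condition at all if Finsler perturbations are allowed.

\subsection{Gauges and conformal perturbations}

Let $\pi:SM\to M$ be the unit tangent bundle, and let $\varphi_t$ be the geodesic flow, with generator $X$. The Jacobi operator $R_v\coloneqq R(\cdot,v)v$ acts on $N_v\coloneqq v^\perp$. A \emph{gauge} is a smooth field $P$ of symmetric endomorphisms of the bundle $N\to SM$, and the curvature in this gauge is
\[
\kappa_P\coloneqq R+\nabla_XP+P^2 .
\]
For surfaces, this is the quantity $\kappa_p$ of Mettler and Paternain \cite{mp19}. Our starting point is the work of Echevarr\'ia Cuesta and Marshall Reber \cite{emr25}. They use the freedom in $p$ to characterize the absence of conjugate points, and they show that an Anosov surface has negative curvature in some gauge \cite[Theorem 1.8]{emr25}.

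We therefore look for a perturbation of $g$ and a gauge at the same time. To make the sectional curvature negative, one must deal with every plane of zero curvature. With a gauge, only the parallel Jacobi fields matter, and only through their averages along the flow.

A \emph{formal flat strip} is a smooth map $\alpha:(-s_0,s_0)\times\R\to M$ such that:
\begin{enumerate}
\item[(i)] each curve $t\mapsto\alpha(s,t)$ is a unit-speed geodesic;
\item[(ii)] $\partial_s\alpha(0,0)$ is a unit vector orthogonal to $\partial_t\alpha(0,0)$;
\item[(iii)] for each $t$, the field $\nabla_t\partial_s\alpha(s,t)$ vanishes to infinite order at $s=0$.
\end{enumerate}
By the Jacobi equation, the sectional curvature of the tangent planes of $\alpha$ then vanishes to infinite order along $s=0$. In particular, there are no formal flat strips if the sectional curvature vanishes only to finite order along every surface in $M$.

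\begin{theorem}\label{thm:smooth}
Let $(M,g)$ be a closed smooth manifold of non-positive curvature with no formal flat strips. Then there exist $u\in\mathcal C^\infty(M,\R)$ and $\varepsilon_0>0$ such that $e^{2\varepsilon u}g$ is Anosov for all $0<\varepsilon<\varepsilon_0$.
\end{theorem}

For analytic metrics, the same argument gives a complete characterization.

\begin{theorem}\label{thm:analytic}
Let $(M,g)$ be a closed real-analytic manifold of non-positive curvature. The following are equivalent.
\begin{enumerate}
\item[(a)] The group $\pi_1(M)$ has no subgroup isomorphic to $\Z^2$.
\item[(b)] There are no flats.
\item[(c)] For some $u\in\mathcal C^\infty(M,\R)$, the metric $e^{2\varepsilon u}g$ is Anosov for all small $\varepsilon>0$.
\item[(d)] The manifold $M$ carries an Anosov Riemannian metric.
\end{enumerate}
\end{theorem}

The new implication is (b)$\Rightarrow$(c). The implications (a)$\Rightarrow$(b) and (d)$\Rightarrow$(a) are theorems of Bangert and Schroeder \cite{bs91} and of Klingenberg \cite{klingenberg74}, respectively. We assume nothing about the size of the set of geodesics with parallel Jacobi fields. As we will see in \S\ref{sec:examples}, it can have positive topological entropy.

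\subsection{Finsler perturbations}

A smooth metric without flats may have genuine flat strips, and then Theorem \ref{thm:smooth} does not apply. We can still treat this case if the conformal factor is allowed to depend on the direction. Identify $T^*M$ with $TM$ using $g$ and, for $f\in\mathcal C^\infty(SM,\R)$, set
\begin{equation}\label{eq:hamiltonian}
H_\varepsilon(x,p)\coloneqq\tfrac12\,e^{-2\varepsilon f(x,p/|p|)}|p|^2,\qquad p\neq0 .
\end{equation}
If $f=u\circ\pi$, this is the Hamiltonian of $e^{2\varepsilon u}g$. If $f$ is \emph{even}, that is, $f(-v)=f(v)$, and $\varepsilon$ is small, it is the Hamiltonian of a reversible Finsler metric. These metrics converge to $g$ in the $\mathcal C^\infty$ topology, away from the zero section, as $\varepsilon\to0$.

\begin{theorem}\label{thm:finsler}
Let $(M,g)$ be a closed smooth manifold of non-positive curvature with Gromov hyperbolic fundamental group. Then there is an even function $f\in\mathcal C^\infty(SM,\R)$ such that the Finsler metric given by \eqref{eq:hamiltonian} is Anosov for all small $\varepsilon>0$.
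\end{theorem}

In particular, the unit tangent bundle of every such manifold carries a smooth contact Anosov flow.

\subsection{Remaining questions}

Our results leave one case of the Riemannian problem open.

\medskip
\noindent\textit{Question.} Let $g$ be a smooth metric of non-positive curvature with formal flat strips but no flats. Is $g$ a limit of Anosov Riemannian metrics?
\medskip

We also make no claim about the sign of the sectional curvature after the perturbation.

\medskip
\noindent\textit{Question.} Is every analytic metric of non-positive curvature without flats a limit of metrics of negative curvature?

\subsection{Organization of the paper}

In \S\ref{sec:gauges}, we show that a suitable pair $(f,P)$ exists unless the parallel Jacobi fields carry what we call a stationary measure. In \S\ref{sec:conformal}, we turn such a measure into a formal flat strip, which proves Theorems \ref{thm:smooth} and \ref{thm:analytic}. In \S\ref{sec:finsler}, we construct a function on $SM$ that is strictly convex along all parallel Jacobi fields and deduce Theorem \ref{thm:finsler}. We close with examples in \S\ref{sec:examples}.

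\section{Gauges and stationary measures}\label{sec:gauges}

From now on, $(M,g)$ is closed and has non-positive curvature. We write $\gamma_v$ for the geodesic with initial velocity $v$, and $\tau_t:N_v\to N_{\varphi_t(v)}$ for parallel transport along it. Set
\[
\cZ_v\coloneqq\ker R_v\subset N_v,\qquad
\cP_v\coloneqq\{w\in N_v\mid \tau_tw\in\cZ_{\varphi_t(v)}\text{ for all }t\in\R\}.
\]
Thus $\cP_v$ consists of the initial values of the parallel Jacobi fields orthogonal to $\gamma_v$. We denote by $\cZ^1$ and $\cP^1$ the compact sets of pairs $(v,w)$ with $w$ a unit vector of $\cZ_v$ and $\cP_v$, respectively. Since the symmetric operator $R(\cdot,w)w$ is non-positive, we have
\begin{equation}\label{eq:null}
R(w,v)v=0=R(v,w)w\qquad\text{for all }(v,w)\in\cZ^1 .
\end{equation}

For $f\in\mathcal C^\infty(SM,\R)$, the \emph{horizontal Hessian} is
\[
\nabla^2_vf(w,w)\coloneqq\frac{d^2}{ds^2}\Big|_{s=0}f(v(s)),
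\]
where $v(s)$ is the parallel transport of $v$ along $s\mapsto\exp(sw)$. If $f=u\circ\pi$, this is $\Hess u(w,w)$. A tangent vector to $TM$, represented by a curve $(x(s),p(s))$, is written as $(J,K)\coloneqq(\partial_sx,\nabla_sp)$.

\subsection{Perturbing with a gauge}

Along a normal Jacobi field $J$, any gauge satisfies
\begin{equation}\label{eq:gauge}
\frac{d}{dt}\langle J,J'-PJ\rangle=|J'-PJ|^2-\langle\kappa_PJ,J\rangle .
\end{equation}
This is the matrix version of the identity in the proof of \cite[Theorem 1.1]{emr25}. We will perturb it, and then apply the criterion of Lewowicz and Wojtkowski \cite{lewowicz80}, \cite[\S5]{wojtkowski00} in the following form. Suppose that a non-singular flow on a closed manifold preserves a continuous subbundle complementary to its generator. If this subbundle has a continuous non-degenerate quadratic form whose derivative along the flow is continuous and positive definite, then the flow is Anosov.

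\begin{proposition}\label{prop:perturb}
Let $f\in\mathcal C^\infty(SM,\R)$ and let $P$ be a gauge such that
\begin{equation}\label{eq:positive}
\nabla^2_vf(w,w)-\langle(\nabla_XP)w,w\rangle>0\qquad\text{for all }(v,w)\in\cZ^1 .
\end{equation}
Then the Hamiltonian flow of \eqref{eq:hamiltonian} on $\{H_\varepsilon=1/2\}$ is Anosov for all small $\varepsilon>0$.
\end{proposition}

\begin{proof}
Write $H_\varepsilon=|p|^2/2-\varepsilon\Phi$. The function $\Phi$ depends smoothly on $\varepsilon$ and equals $|p|^2f$ at $\varepsilon=0$. In terms of its horizontal and vertical gradients, Hamilton's equations are
\[
\dot x=p-\varepsilon\nabla^{\mathsf v}\Phi,\qquad \nabla_tp=\varepsilon\nabla^{\mathsf h}\Phi .
\]
Differentiating along a family of solutions, we get
\begin{align*}
\nabla_tJ&=K-\varepsilon\nabla_s(\nabla^{\mathsf v}\Phi),\\
\nabla_tK&=-R(J,p)p+\varepsilon R(J,\nabla^{\mathsf v}\Phi)p+\varepsilon\nabla_s(\nabla^{\mathsf h}\Phi),
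\end{align*}
where the terms involving $\nabla_s$ are linear functions of $(J,K)$. Since $H_\varepsilon$ is homogeneous in $p$, its flow on $\{H_\varepsilon=1/2\}$ is a Reeb flow. It preserves the contact distribution
\[
\xi_\varepsilon\coloneqq\{(J,K)\mid\langle J,p\rangle=0,\ dH_\varepsilon(J,K)=0\},
\]
which tends to $N\times N$ as $\varepsilon\to0$.

Extend $P$ to be homogeneous of degree zero in $p$ and to vanish on $\R p$. Consider the form of \eqref{eq:gauge} in the gauge $\varepsilon P$, namely
\[
Q_\varepsilon(J,K)\coloneqq\langle J,K-\varepsilon PJ\rangle .
\]
It is non-degenerate on $\xi_\varepsilon$ for small $\varepsilon$. The equations above give $\dot Q_\varepsilon=A+\varepsilon B_\varepsilon$, where
\begin{align*}
A&=|K|^2-\langle R(J,p)p,J\rangle,\\
B_\varepsilon&=\langle\nabla_s(\nabla^{\mathsf h}\Phi),J\rangle-\langle\nabla_s(\nabla^{\mathsf v}\Phi),K\rangle+\langle R(J,\nabla^{\mathsf v}\Phi)p,J\rangle-\frac{d}{dt}\langle PJ,J\rangle .
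\end{align*}
Note that $A\geq0$ for all $(p,J,K)$, and that $B_\varepsilon$ is continuous in $(\varepsilon,p,J,K)$.

Let us evaluate $B_0$ at $p=v$, $J=w$, $K=0$, where $(v,w)\in\cZ^1$. The first term is $\nabla_v^2f(w,w)$ and the second is zero. The third equals $\langle R(v,w)w,\nabla^{\mathsf v}\Phi\rangle$, which vanishes by \eqref{eq:null}. The last is $-\langle(\nabla_XP)w,w\rangle$. Hence $B_0>0$ at these points by \eqref{eq:positive}.

Suppose now that there are $\varepsilon_j\to0^+$ and unit vectors of $\xi_{\varepsilon_j}$ at which $\dot Q_{\varepsilon_j}\leq0$. At these vectors, $0\leq A\leq-\varepsilon_jB_{\varepsilon_j}$. A subsequence converges to a unit vector $(J,K)\in N_v\times N_v$ at which $A=0$ and $B_0\leq0$. But $A=0$ forces $K=0$ and $J\in\cZ_v$, which contradicts the previous paragraph. Thus $\dot Q_\varepsilon$ is positive definite on $\xi_\varepsilon$ for small $\varepsilon>0$, and the criterion applies.
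\end{proof}

\subsection{The obstruction}

Let $\cV\subset\mathcal C^\infty(SM,\R)$ be a linear subspace. We say that a Borel probability measure $m$ on $\cP^1$ is \emph{$\cV$-stationary} if its projection to $SM$ is flow-invariant and
\begin{equation}\label{eq:stationary}
\int_{\cP^1}\nabla^2_vf(w,w)\,dm=0\qquad\text{for all }f\in\cV .
\end{equation}
The next result is a Hahn--Banach alternative of the kind introduced by Sullivan \cite{sullivan76}. It is the gauge that forces the measure to live on $\cP^1$ and to have an invariant projection.

\begin{proposition}\label{prop:duality}
If there is no $\cV$-stationary measure, then \eqref{eq:positive} holds for some $f\in\cV$ and some gauge $P$.
\end{proposition}

\begin{proof}
We may assume that $\cZ^1\neq\emptyset$. As $f$ and $P$ vary, the left-hand sides of \eqref{eq:positive} form a linear subspace of $\mathcal C^0(\cZ^1,\R)$. Suppose that it contains no positive function. By the Hahn--Banach theorem, it is annihilated by a probability measure $m$ on $\cZ^1$. We show that $m$ is $\cV$-stationary. Taking $P=0$ gives the integral identity in \eqref{eq:stationary}.

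Let $\nu$ be the projection of $m$ to $SM$, let $m_v$ be the conditional measures, and set $a(v)\coloneqq\int w\otimes w\,dm_v$. This is a non-negative symmetric endomorphism of $N_v$ with trace one and image in $\cZ_v$. Taking $f=0$, we get
\[
\int_{SM}\tr(a\,\nabla_XP)\,d\nu=0
\]
for every gauge $P$. Apply this to the gauges $P_t\coloneqq\tau_t^{-1}(P\circ\varphi_t)\tau_t$, which satisfy $\partial_tP_t=\nabla_XP_t$. It follows that $\int\tr(aP_t)\,d\nu$ does not depend on $t$.

When $P$ is a function times the identity, this says that $\nu$ is flow-invariant. For general $P$, it then says that, for each $t$,
\[
a(\varphi_t(v))=\tau_t\,a(v)\,\tau_t^{-1}\qquad\text{for $\nu$-almost every }v .
\]
Hence, for almost every $v$, the map $\tau_t$ sends the image of $a(v)$ into $\cZ_{\varphi_t(v)}$ for all rational $t$, and so for all $t$ by continuity. The image of $a(v)$ therefore lies in $\cP_v$. Since $m_v$ is concentrated on this image, $m$ is concentrated on $\cP^1$.
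\end{proof}

\section{Conformal perturbations}\label{sec:conformal}

In this section, $\cV$ is the space of functions $u\circ\pi$ with $u\in\mathcal C^\infty(M,\R)$. We treat the smooth and analytic cases together, writing $\sC$ for either $\mathcal C^\infty$ or $\mathcal C^\omega$. Our aim is the following.

\begin{proposition}\label{prop:strip}
If $g$ is of class $\sC$ and has a $\cV$-stationary measure, then it has a formal flat strip of class $\sC$.
\end{proposition}

Functions on $M$ cannot tell apart two geodesics through the same point. Stationarity will therefore only show that the footpoint $\pi(v)$ can be moved in the direction $w$, whereas a strip requires $v$ to be moved by parallel transport. Recurrence closes this gap.

\subsection{Invariant subbundles}

The first step below is Pesin's argument for non-zero Lyapunov exponents \cite{pesin77}. The second is an infinitesimal form of the shearing argument for unipotent flows \cite{ratner83}.

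\begin{lemma}\label{lem:recurrence}
Let $\nu$ be a finite $\varphi_1$-invariant Borel measure on $SM$. Let $E_v\subset T_v(SM)$ be a measurable field of subspaces with $d\varphi_1(E_v)=E_{\varphi_1(v)}$ almost everywhere. Then, for almost every $v$ such that $\cP_v\cap d\pi(E_v)\neq\{0\}$, there is a non-zero $w\in\cP_v$ with $(w,0)\in E_v$.
\end{lemma}

\begin{proof}
Let $\cP_v^\perp$ be the orthogonal complement of $\cP_v$ in $N_v$. Both spaces are preserved by parallel transport and by the Jacobi operator. We thus have a flow-invariant splitting
\[
T_v(SM)=\R X\oplus C_v\oplus D_v,\qquad C_v\coloneqq\cP_v\times\cP_v,\quad D_v\coloneqq\cP_v^\perp\times\cP_v^\perp .
\]
On $C$, the flow acts by
\begin{equation}\label{eq:shear}
d\varphi_t(w,w')=\big(\tau_t(w+tw'),\tau_tw'\big),
\end{equation}
so all Lyapunov exponents on $\R X\oplus C$ vanish.

We claim that, almost everywhere, no exponent on $D$ vanishes. Let $D^u_v\subset D_v$ be the space of Jacobi fields that are bounded for $t\leq0$. This is the unstable Green space of the Jacobi equation on $\cP^\perp$, so it has half the dimension of $D_v$. For $J\in D_v^u\setminus\{0\}$, we have
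\[
\tfrac12\big(|J|^2\big)''=|J'|^2-\langle RJ,J\rangle\geq0 .
\]
Thus $|J|$ is non-decreasing. It is not constant, since otherwise $J$ would be parallel. By compactness of the unit sphere of $D^u_v$, every $v$ lies in one of the sets
\[
U_k\coloneqq\{v\mid |J(k)|\geq(1+1/k)|J(-k)|\text{ for all }J\in D_v^u\},\qquad k=1,2,\dots
\]
By the Birkhoff ergodic theorem, almost every $v\in U_k$ returns to $U_k$ with positive frequency under $\varphi_{2k}$. For such $v$, all non-zero elements of $D_v^u$ grow exponentially. Hence at least half of the exponents on $D$ are positive. Reversing time, at least half are negative, which proves the claim.

Applying the Oseledets theorem to $E$, we now obtain
\[
E_v=\big(E_v\cap(\R X\oplus C_v)\big)\oplus(E_v\cap D_v)
\]
almost everywhere. If a vector of $E_v$ projects to a non-zero $w\in\cP_v$, its first component has the form $(w,w')\in C_v$. So it suffices to work on the invariant set where $E\cap C\neq\{0\}$. There, define
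\[
\delta(v)\coloneqq\min\{|w'|\mid (w,w')\in E_v\cap C_v,\ |w|^2+|w'|^2=1\}.
\]
By \eqref{eq:shear}, we have $\delta(\varphi_j(v))\to0$ as $j\to\infty$. The Poincar\'e recurrence theorem then gives $\delta=0$ almost everywhere, as desired.
\end{proof}

\subsection{Submanifolds of least dimension}

Fix a $\cV$-stationary measure $m$, and let $\nu$ be its projection to $SM$. Let $k$ be the least dimension of an embedded submanifold of $SM$ of class $\sC$ with positive $\nu$-measure. Submanifolds need not be closed, and we allow $k=2n-1$. The next lemma uses the usual first step in the proof of Sard's theorem; see \cite[\S3]{ik14} for a similar use of it.

\begin{lemma}\label{lem:envelope}
Let $L,L'\subset SM$ be $k$-dimensional submanifolds of class $\sC$.
\begin{enumerate}
\item[(a)] A function $F:L\to\R$ of class $\sC$ vanishes to infinite order at $\nu$-almost every point of $\{F=0\}$.
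\item[(b)] We have $T_vL=T_vL'$ for $\nu$-almost every $v\in L\cap L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a chart, each zero of finite order lies in a set $\{\partial^IF=0,\ d(\partial^IF)\neq0\}$ for some multi-index $I$. These are countably many submanifolds of dimension $k-1$, so they are $\nu$-null. This proves (a). For (b), apply (a) to the restrictions to $L$ of local defining functions of $L'$.
\end{proof}

We now use \eqref{eq:stationary}.

\begin{lemma}\label{lem:tangent}
Let $L\subset SM$ be a $k$-dimensional submanifold of class $\sC$. For $m$-almost every $(v,w)$ with $v\in L$, we have $w\in d\pi(T_vL)$.
\end{lemma}

\begin{proof}
Given $\rho\in\mathcal C^\infty(M,\R)$ and $\delta>0$, the function $u\coloneqq(\rho^2+\delta^2)^{1/2}$ satisfies
\[
\Hess u=\frac{\delta^2}{u^3}\,d\rho\otimes d\rho+\frac{\rho}{u}\Hess\rho .
\]
The first coefficient is positive, and it is at least $1/(3\delta)$ where $|\rho|\leq\delta$. Hence \eqref{eq:stationary} gives
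\begin{equation}\label{eq:slab}
\int_{\{|\rho\circ\pi|\leq\delta\}}d\rho(w)^2\,dm\leq3\delta\,\Vert\Hess\rho\Vert_\infty .
\end{equation}

Let $L_d$ be the set where $\pi|_L$ has rank exactly $d$. There is nothing to prove on $L_n$, so take $d<n$. Near a point of $L_d$, we can choose coordinates $(y,z)\in\R^d\times\R^{k-d}$ on $L$ and $(y,x)\in\R^d\times\R^{n-d}$ on $M$, of class $\sC$, in which
\[
\pi(y,z)=(y,G(y,z)).
\]
Then $L_d=\{\partial_zG=0\}$. It suffices to work in a compact cube of this chart. Let $Y$ be the set of points of the cube where $\partial_zG$ vanishes to infinite order. By Lemma \ref{lem:envelope}(a), it contains almost every point of $L_d$ in the cube. At $v=(y,z)\in Y$, the space $d\pi(T_vL)$ is the common kernel of the covectors
\[
\theta^j_v\coloneqq dx_j-\partial_yG_j(y,z)\,dy,\qquad 1\leq j\leq n-d .
\]

Fix $j$ and a small $\sigma>0$. In what follows, the constants $C$ and $C'$ do not depend on $\sigma$. Choose at most $C\sigma^{-k}$ points $z_i$ that are $\sigma$-dense in the range of $z$, and set
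\[
\rho_i(y,x)\coloneqq x_j-G_j(y,z_i).
\]
We multiply these functions by a fixed cutoff equal to one near the image of the cube. They then become smooth functions on $M$ with uniformly bounded Hessians. If $v=(y,z)\in Y$ and $|z-z_i|\leq\sigma$, Taylor's formula at $v$ yields
\[
|\rho_i(\pi(v))|=|G_j(y,z)-G_j(y,z_i)|\leq C\sigma^{k+1},\qquad |d_{\pi(v)}\rho_i-\theta_v^j|\leq C\sigma .
\]
Applying \eqref{eq:slab} to each $\rho_i$, we obtain
\[
\int_{\{v\in Y\}}\theta_v^j(w)^2\,dm\leq2C^2\sigma^2+2\sum_i\int_{\{|\rho_i\circ\pi|\leq C\sigma^{k+1}\}}d\rho_i(w)^2\,dm\leq C'\sigma .
\]
Letting $\sigma\to0$ shows that $\theta^j_v(w)=0$ for $m$-almost every $(v,w)$ with $v\in Y$.
\end{proof}

\subsection{Building the strip}

We can now combine the two lemmas.

\begin{proof}[Proof of Proposition \ref{prop:strip}]
Let $L$ be a $k$-dimensional submanifold of class $\sC$ with $\nu(L)>0$. Shrinking it, we may assume that $N|_L$ and the conormal bundle of $L$ are trivial. On the set $\Lambda\coloneqq\bigcup_{j\in\Z}\varphi_j(L)$, define $E_v\coloneqq T_v(\varphi_j(L))$ for $v\in\varphi_j(L)$. By Lemma \ref{lem:envelope}(b), this field is well defined and $d\varphi_1$-invariant almost everywhere.

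Since $m$ is concentrated on $\cP^1$, Lemma \ref{lem:tangent} shows that $\cP_v\cap d\pi(E_v)\neq\{0\}$ for almost every $v\in L$. By Lemma \ref{lem:recurrence}, applied to $\nu|_\Lambda$, the space
\[
W_v\coloneqq\{w\in\cP_v\mid(w,0)\in T_vL\}
\]
is non-zero for almost every $v\in L$.

The space $W_v$ is the common kernel of a countable family $\mathcal F$ of linear forms on $N_v$, each of class $\sC$ in $v\in L$. Indeed, we may take the components of $w\mapsto\tau_t^{-1}R_{\varphi_t(v)}\tau_tw$ for rational $t$, together with the pairings of $(w,0)$ with a conormal frame of $L$. As $\mathcal F$ has only countably many finite subsets, there are a set $Y\subset L$ of positive measure and a finite subfamily which, at each $v\in Y$, is linearly independent and has common kernel $W_v\neq\{0\}$.

On the open set where this subfamily is independent, its common kernel is a subbundle of $N$ of class $\sC$. Choose a local unit section $w(v)$ of class $\sC$ whose domain meets $Y$ in a set of positive measure. Every form in $\mathcal F$, evaluated on $w(v)$, vanishes on that set. By Lemma \ref{lem:envelope}(a), there is a point $v_0\in Y$ at which all of these functions vanish to infinite order.

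Let $Z(v)$ be the projection of $(w(v),0)$ to $T_vL$, orthogonal for the Sasaki metric. Let $v(s)$ be the integral curve of $Z$ through $v_0$, and set $\alpha(s,t)\coloneqq\gamma_{v(s)}(t)$. This map is of class $\sC$. The Jacobi field $J_s\coloneqq\partial_s\alpha(s,\cdot)$ has initial data
\[
Z(v(s))=(w(v(s)),0)+O(s^\infty),
\]
so conditions (i) and (ii) hold. The parallel field $w_s(t)\coloneqq\tau_tw(v(s))$ satisfies
\[
w_s''+Rw_s=O(s^\infty)
\]
locally uniformly in $t$, because the Taylor coefficients in $s$ vanish for rational $t$, and hence for all $t$. Thus $J_s-w_s$ solves an inhomogeneous Jacobi equation whose initial data and right-hand side are $O(s^\infty)$. By Gr\"onwall's inequality, $\nabla_tJ_s=\nabla_t(J_s-w_s)=O(s^\infty)$ for each $t$, which is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By Proposition \ref{prop:strip} with $\sC=\mathcal C^\infty$, there is no $\cV$-stationary measure. Proposition \ref{prop:duality} gives $f=u\circ\pi$ and a gauge satisfying \eqref{eq:positive}, and Proposition \ref{prop:perturb} finishes the proof.
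\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Bangert and Schroeder \cite{bs91} proved that a closed analytic manifold of non-positive curvature with a flat has a subgroup $\Z^2$ in its fundamental group. This gives (a)$\Rightarrow$(b). Klingenberg \cite{klingenberg74} proved that every abelian subgroup of the fundamental group of a closed Anosov manifold is cyclic. This gives (d)$\Rightarrow$(a), and (c)$\Rightarrow$(d) is clear.

Suppose that (c) fails. By Propositions \ref{prop:perturb} and \ref{prop:duality}, there is a $\cV$-stationary measure, so Proposition \ref{prop:strip} gives an analytic formal flat strip $\alpha$. By analyticity, $\nabla_t\partial_s\alpha$ vanishes identically, and so $|\partial_s\alpha|$ does not depend on $t$. Lift $\alpha$ to $\widetilde M$. For small $s\neq0$, the geodesics $\alpha(0,\cdot)$ and $\alpha(s,\cdot)$ have distinct images and stay at bounded distance. They therefore bound a flat strip \cite[Theorem II.2.13]{bh99}.

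Let $\Pi$ be the tangent plane of this strip at an interior point $x$. The function
\[
(a,b)\mapsto d(\exp_xa,\exp_xb)^2-|a-b|^2
\]
is analytic on $\Pi\times\Pi$ and vanishes near the origin, so it vanishes everywhere. Hence $\exp_x(\Pi)$ is a flat, and (b) fails.
\end{proof}

\begin{remark}
For a fixed gauge, \eqref{eq:positive} is an open condition on $u$ in the $\mathcal C^2$ topology. The function $u$ in Theorem \ref{thm:analytic} can therefore be chosen analytic.
\end{remark}

\section{Finsler perturbations}\label{sec:finsler}

We now allow all even functions on $SM$. To rule out stationary measures, it is enough to find one such function whose horizontal Hessian is positive on $\cP^1$. We work on the universal cover and keep the same notation there.

\subsection{Second variation along a parallel Jacobi field}

Composing a function with $\varphi_t$ usually makes its second derivatives grow exponentially in $t$. The next lemma shows that this does not happen in the directions of $\cP$.

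\begin{lemma}\label{lem:commute}
For $(v,w)\in\cP^1$, $\eta\in\mathcal C^\infty(\widetilde M,\R)$, and $t\in\R$, we have
\[
\nabla^2_v(\eta\circ\pi\circ\varphi_t)(w,w)=\Hess\eta(\tau_tw,\tau_tw).
\]
\end{lemma}

\begin{proof}
Let $v(s)$ be the parallel transport of $v$ along $s\mapsto\exp(sw)$, and set
\[
\alpha(s,t)\coloneqq\gamma_{v(s)}(t),\qquad T\coloneqq\partial_t\alpha,\qquad J\coloneqq\partial_s\alpha,\qquad a\coloneqq\nabla_sJ .
\]
Along $s=0$, we have $J=\tau_tw$, so it suffices to show that $a=0$ there. We also have $\nabla_sT=\nabla_tJ=0$ and, by \eqref{eq:null}, $R(T,J)J=0$ along $s=0$. Applying $\nabla_s$ to the Jacobi equation and commuting derivatives, we are left with
\begin{equation}\label{eq:second}
\nabla_t^2a+R(a,T)T=-(\nabla_JR)(J,T)T\qquad\text{at }s=0 .
\end{equation}

Let $e$ be a parallel field along $\gamma_v$. The second Bianchi identity gives
\[
\langle(\nabla_JR)(J,T)T,e\rangle=-\langle(\nabla_TR)(e,J)J,T\rangle-\langle(\nabla_eR)(J,T)J,T\rangle .
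\]
The first term vanishes because $\langle R(e,J)J,T\rangle=\langle R(T,J)J,e\rangle$ is zero for all $t$. The second is the derivative of the sectional curvature as the plane spanned by $J$ and $T$ is transported in the direction $e$. It vanishes because zero is the maximum of the sectional curvature. Hence \eqref{eq:second} is the Jacobi equation.

Finally, $a(0,0)=0$ because $\alpha(\cdot,0)$ is a geodesic, and
\[
\nabla_ta=\nabla_s\nabla_sT+R(T,J)J=0
\]
at $(0,0)$ because $v(s)$ is parallel. It follows that $a(0,t)=0$ for all $t$.
\end{proof}

\subsection{A convex function}

The squared distance to a fixed geodesic is strictly convex across all geodesics parallel to it. Lemma \ref{lem:commute} lets us cut this function off at times $\pm T$ with a loss of convexity that does not depend on $T$.

\begin{proposition}\label{prop:convex}
If there are no flats, then there is an even function $f\in\mathcal C^\infty(SM,\R)$ with $\nabla^2_vf(w,w)>0$ for all $(v,w)\in\cP^1$.
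\end{proposition}

\begin{proof}
The widths of the flat strips in $\widetilde M$ are bounded by some constant $\omega$. Otherwise, translates of wider and wider strips would converge to a flat.

For $y\in S\widetilde M$, let $r_y(x)$ be the squared distance from $x$ to the line $\gamma_y(\R)$. This is smooth in $(x,y)$. Let $e\in T_x\widetilde M$ be the unit tangent of $\gamma_y$ at the point closest to $x$, transported to $x$ along the perpendicular. Parameterize this perpendicular by $[0,1]$. The second variation formula and non-positive curvature give
\[
\tfrac12\Hess r_y(w,w)\geq\int_0^1|J'|^2\geq|w|^2-\langle w,e\rangle^2,
\]
where $J$ is a Jacobi field along the perpendicular with $J(0)$ tangent to $\gamma_y$ and $J(1)=w$. If $\gamma_v$ and $\gamma_y$ stay at bounded distance, they have the same image or bound a flat strip, so $e=v$ at $\pi(v)$. In that case,
\begin{equation}\label{eq:parallel}
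r_y(\pi(v))\leq\omega^2\qquad\text{and}\qquad\Hess r_y\geq2g\ \text{ on }N_v .
\end{equation}

Choose a smooth function $\beta:[0,\infty)\to[0,b]$, for some finite $b$, with $\beta(s)=s$ when $s\leq\omega^2+1$. Let
\[
\eta(x,x')\coloneqq\big(1+d(x,x')^2\big)^{1/2}-1 .
\]
Since the curvature is bounded below, the Hessian of $\eta$ in $x$ is at most $Cg$ for some constant $C>0$. For $T>0$, define a smooth function on $S\widetilde M\times S\widetilde M$ by
\[
\psi(v,y)\coloneqq\beta\big(r_y(\pi(v))\big)-\frac1{4C}\Big(\eta\big(\gamma_v(T),\gamma_y(T)\big)+\eta\big(\gamma_v(-T),\gamma_y(-T)\big)\Big).
\]
If $\psi(v,y)\geq-1$, the two geodesics are within distance $D\coloneqq1+4C(b+1)$ at times $\pm T$. By convexity of the distance,
\begin{equation}\label{eq:close}
d(\gamma_v(t),\gamma_y(t))\leq D\qquad\text{for }|t|\leq T .
\end{equation}

We claim that, for large $T$, the inequality $\psi(v,y)\geq-1$ implies $\Hess(\beta\circ r_y)\geq g$ on $N_v$. If not, take counterexamples $(v_j,y_j)$ with $T_j\to\infty$. After applying deck transformations and passing to a subsequence, they converge to a pair $(v,y)$. Since $D$ does not depend on $T$, the geodesics $\gamma_v$ and $\gamma_y$ stay at bounded distance, and \eqref{eq:parallel} gives a contradiction by continuity.

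Fix such a $T$. By the claim and Lemma \ref{lem:commute},
\begin{equation}\label{eq:psi}
\nabla^2_v\big(\psi(\cdot,y)\big)(w,w)\geq1-\frac{2C}{4C}=\frac12
\end{equation}
whenever $(v,w)\in\cP^1$ and $\psi(v,y)\geq-1$. Let $\Theta:\R\to\R$ be smooth and convex, equal to zero on $(-\infty,-1]$, and with $\Theta'>0$ on $(-1,\infty)$. With $\mu$ the Liouville measure, set
\[
f(v)\coloneqq\int_{S\widetilde M}\Theta(\psi(v,y))\,d\mu(y).
\]
By \eqref{eq:close}, the integrand vanishes unless $d(\pi(v),\pi(y))\leq D$, so $f$ is smooth. It is invariant under deck transformations, and it is even because $\psi(-v,-y)=\psi(v,y)$. For $(v,w)\in\cP^1$, the convexity of $\Theta$ and \eqref{eq:psi} give
\[
\nabla^2_vf(w,w)\geq\frac12\int_{S\widetilde M}\Theta'(\psi(v,y))\,d\mu(y).
\]
The right-hand side is positive since $\psi(v,v)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finsler}]
Since $\pi_1(M)$ is Gromov hyperbolic, there are no flats. Let $\cV$ be the space of even functions. By Proposition \ref{prop:convex}, no measure on $\cP^1$ satisfies \eqref{eq:stationary}. The result now follows from Propositions \ref{prop:duality} and \ref{prop:perturb}.
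\end{proof}

\section{Examples on hyperbolic manifolds}\label{sec:examples}

We finish by showing that the metrics in Theorem \ref{thm:analytic} can fail to be Anosov on a large set of geodesics.

\begin{proposition}
For each $n\geq3$, there is a closed analytic $n$-manifold of non-positive curvature without flats such that the geodesic flow on $\{v\mid\cP_v\neq\{0\}\}$ has positive topological entropy.
\end{proposition}

\begin{proof}
Take a closed hyperbolic $n$-manifold $M$ with a closed, embedded, two-sided, totally geodesic hypersurface $\Sigma$ \cite{millson76}. On a collar $\{|r|<2r_0\}$ with $r_0\leq1$, its metric is $dr^2+\cosh^2(r)\,g_\Sigma$. Replace $\cosh r$ by a smooth, even, positive function $h$ such that $h=\cosh r$ for $|r|\geq r_0$, $h=h(0)+r^4$ near zero, and $h''>0$ away from zero. Call the new metric $g_1$. In the collar, a plane making an angle $\vartheta$ with $\partial_r$ has curvature
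\[
-\cos^2\vartheta\,\frac{h''}{h}-\sin^2\vartheta\,\frac{1+(h')^2}{h^2}.
\]
Hence all sectional curvatures of $g_1$ are at most $-c\,d(\cdot,\Sigma)^2$ for some $c>0$. Moreover, $\Sigma$ is totally geodesic, and $\partial_r$ is a parallel Jacobi field along each of its geodesics.

The metric $g_1$ is analytic near $\Sigma$. By Cartan's Theorem B \cite{cartan57}, some analytic symmetric tensor $g_2$ on $M$ has the same $3$-jet as $g_1$ along $\Sigma$. By Cartan's Theorem A and a partition of unity, $g_1-g_2$ is a finite sum $\sum\rho_ik_i$, where the $k_i$ are smooth symmetric tensors and the $\rho_i$ are analytic functions with zero $3$-jet along $\Sigma$. Approximating the $k_i$ by analytic tensors, we get an analytic metric $g$ that is as $\mathcal C^4$-close to $g_1$ as we like and has the same $3$-jet along $\Sigma$.

For a close enough approximation, the sectional curvatures of $g$ and $g_1$ differ by at most $\frac c2\,d(\cdot,\Sigma)^2$, so $g$ has non-positive curvature. It has no flats because $\pi_1(M)$ is Gromov hyperbolic. Along $\Sigma$, it has the same connection and curvature as $g_1$, so $\cP_v\neq\{0\}$ for all $v\in S\Sigma$. Since $\Sigma$ has constant negative curvature and dimension at least two, its geodesic flow has positive entropy.
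\end{proof}

If we instead take $h$ convex and constant near zero, we get a smooth metric with flat strips and no flats. Theorem \ref{thm:finsler} applies to this metric, while Theorem \ref{thm:smooth} does not.

\begin{thebibliography}{ECMR25}

\bibitem[Ano67]{anosov67}
D.~V. Anosov, \emph{Geodesic flows on closed Riemann manifolds with negative curvature}, Trudy Mat. Inst. Steklov. \textbf{90} (1967), 3--210.

\bibitem[BS91]{bs91}
V.~Bangert and V.~Schroeder, \emph{Existence of flat tori in analytic manifolds of nonpositive curvature}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{24} (1991), 605--634.

\bibitem[BH99]{bh99}
M.~R. Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, Berlin, 1999.

\bibitem[Car57]{cartan57}
H.~Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France \textbf{85} (1957), 77--99.

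\bibitem[Ebe72]{eberlein72}
P.~Eberlein, \emph{Geodesic flow in certain manifolds without conjugate points}, Trans. Amer. Math. Soc. \textbf{167} (1972), 151--170.

\bibitem[Ebe73]{eberlein73}
P.~Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. \textbf{8} (1973), 437--463.

\bibitem[EO73]{eo73}
P.~Eberlein and B.~O'Neill, \emph{Visibility manifolds}, Pacific J. Math. \textbf{46} (1973), 45--109.

\bibitem[ECMR25]{emr25}
J.~Echevarr\'ia Cuesta and J.~Marshall Reber, \emph{Thermostats without conjugate points}, arXiv:2501.01923 (2025).

\bibitem[GR26]{gr26}
G.~B. Guglielmo and R.~Ruggiero, \emph{Path connectivity of Anosov metrics on surfaces}, arXiv:2601.08656 (2026).

\bibitem[IK14]{ik14}
S.~Ivanov and V.~Kapovitch, \emph{Manifolds without conjugate points and their fundamental groups}, J. Differential Geom. \textbf{96} (2014), 223--240.

\bibitem[JR14]{jr14}
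D.~Jane and R.~O. Ruggiero, \emph{Boundary of Anosov dynamics and evolution equations for surfaces}, Math. Nachr. \textbf{287} (2014).

\bibitem[Kli74]{klingenberg74}
W.~Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. \textbf{99} (1974), 1--13.

\bibitem[Lew80]{lewowicz80}
J.~Lewowicz, \emph{Lyapunov functions and topological stability}, J. Differential Equations \textbf{38} (1980), 192--209.

\bibitem[MP19]{mp19}
T.~Mettler and G.~P. Paternain, \emph{Holomorphic differentials, thermostats and Anosov flows}, Math. Ann. \textbf{373} (2019), 553--580.

\bibitem[Mil76]{millson76}
J.~J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem[Pes77]{pesin77}
Ya.~B. Pesin, \emph{Geodesic flows on closed Riemannian manifolds without focal points}, Math. USSR-Izv. \textbf{11} (1977), 1195--1228.

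\bibitem[Rat83]{ratner83}
M.~Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. \textbf{118} (1983), 277--313.

\bibitem[Sul76]{sullivan76}
D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem[Woj00]{wojtkowski00}
M.~P. Wojtkowski, \emph{Magnetic flows and Gaussian thermostats on manifolds of negative curvature}, Fund. Math. \textbf{163} (2000), 177--191.

\end{thebibliography}

\end{document}
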